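\documentclass[12pt]{article}

\usepackage{times}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{parskip}

\newtheorem{Definition}[equation]{Definition}
\newtheorem{Walk}{Random Walk}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}

\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}

\title{Optimal mixing times for sweeps of lazy transpositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
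\begin{document}

\maketitle

\begin{abstract}
We show that any three random butterfly networks in series shuffle a deck of $n=2^d$ cards, and that after any five, every order has probability $(1+o(1))/n!$. Both numbers are optimal. In particular, the iterated Bene\v{s} network has cutoff at $3\log_2 n$ layers with a bounded window. The proof bounds the Schatten $4$--norm of one butterfly, with the best possible exponent, in every irreducible representation of $S_n$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A lazy transposition exchanges two cards or leaves them alone, according to a fair coin. In \cite{White}, White finds the separation mixing time of the shuffle which applies lazy transpositions to randomly chosen pairs. We consider the case where the pairs are fixed in advance, so that the coins are the only source of randomness.

Label $n=2^d$ positions by the vertices of a hypercube. Apply independent lazy transpositions along all edges in direction $1$, then all edges in direction $2$, and so on up to direction $d$. We call this a \emph{butterfly}. It sends each single card to an exactly uniform position, and our main result says how many butterflies it takes to mix the whole deck.

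\begin{Theorem}\label{thm:main}
Apply independent butterflies to a deck of $n=2^d$ cards, with arbitrary fixed permutations between them. Uniformly in these permutations, as $d\to\infty$:
\begin{enumerate}
\item After three butterflies, the total variation and $L^2$ distances from the uniform distribution are at most $n^{-1/4+o(1)}$.
\item After five butterflies, every order of the deck has probability $(1+\theta)/n!$ with $|\theta|\le n^{-1/4+o(1)}$. In particular, the separation distance tends to zero.
\end{enumerate}
Neither three nor five can be replaced by a smaller number, even if we ask only that the distances in (1), or $\max|\theta|$ in (2), tend to zero.
\end{Theorem}

The fixed permutations allow each butterfly to take the directions in its own order. The worst case is the \emph{zigzag shuffle}, whose steps use the directions $1,2,\dots,d,d-1,\dots,1,2,\dots$. For this shuffle we find two mixing times exactly, and a third up to an additive constant.

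\begin{Theorem}\label{thm:zigzag}
As $d\to\infty$, the zigzag shuffle has the following cutoffs.
\begin{enumerate}
\item The total variation distance tends to $0$ at step $3d-2$. For each fixed $s\ge1$, it is at least $1-\frac{40}{s}-o(1)$ at step $3d-2-s$.
\item The $L^2$ distance tends to $\infty$ at step $3d-3$ and to $0$ at step $3d-2$.
\item The uniform distance tends to $\infty$ at step $5d-5$ and to $0$ at step $5d-4$.
\end{enumerate}
\end{Theorem}

Section \ref{sec:mixing} deduces both theorems from a single estimate, Proposition \ref{prop:key}. That estimate is proved in Section \ref{sec:key}.

\subsection{History of the problem}

Diaconis and Shahshahani \cite{DS} proved cutoff for random transpositions using characters of $S_n$. White \cite{White} obtained cutoff in separation distance from a strong stationary time, and Francis and Nestoridi \cite{FN} found the separation profile. All of these arguments use the fact that the walk is invariant under conjugation. A fixed schedule has no such symmetry. The best known schedule is due to Thorp \cite{Thorp}.

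\begin{Walk}\label{wal:thorp}
Cut the deck exactly in half, and interleave the halves by dropping one card from each, in random order, until both are exhausted. When $n=2^d$, each block of $d$ such shuffles is a butterfly.
\end{Walk}

Counting coin tosses shows that Random Walk \ref{wal:thorp} needs at least $2d-O(1)$ steps. Morris gave the first upper bound polynomial in $d$ in \cite{Morris1} and improved it to $O(d^3)$ in \cite{Morris2}, and Jiang \cite{Jiang} reached $O(d^{5/3})$. Preprints of OpenAI from September 2026 show that a bounded number of butterflies is enough. They give $1600$ butterflies \cite{OAI1} and then $512$ \cite{OAI2} for total variation, and an absolute number for $L^2$ \cite{OAI4}. Theorem \ref{thm:main} reduces these numbers to three, for any order of the directions.

\begin{Walk}\label{wal:zigzag}
At each step of the zigzag shuffle, apply independent lazy transpositions along all hypercube edges in the current direction. The directions run from $1$ up to $d$, back down to $1$, and so on.
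\end{Walk}

Repeating a direction immediately has no effect, so $k$ butterflies taken alternately forwards and backwards make up $k(d-1)+1$ steps of Random Walk \ref{wal:zigzag}. The first $2d-1$ steps are the network of Bene\v{s} \cite{Benes} with its switches set at random. This network can produce every permutation, and Gelman and Ta-Shma \cite{GT} showed that it nearly randomises unordered sets of up to about $\sqrt n$ cards. Theorem \ref{thm:zigzag} shows that it does not randomise the deck, and that almost all of a third butterfly is needed.

Several of our tools have been used on this problem before. The series of OpenAI preprints bounds a butterfly one representation at a time, and, as we recall them, uses cycles in Bene\v{s} routings, cancellation of isolated cards, and density matrices on signed tensor powers; see in particular \cite{OAI3,OAI4}. We do not use their results. The main new ingredients here are the recursion in Lemma \ref{lem:cycles} and the transfer in Proposition \ref{prop:cross}, which lose nothing in the exponent.

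\subsection{Notation}

If $\nu$ is a probability measure on $S_n$, its total variation, $L^2$ and uniform distances are $\frac12\|n!\nu-1\|_1$, $\|n!\nu-1\|_2$ and $\|n!\nu-1\|_\infty$, with norms taken under the uniform measure. Its separation distance is $\max(1-n!\nu)$. None of these increases as a shuffle continues. Measures are regarded as elements of the group algebra, and in a product the rightmost factor acts first.

\begin{Definition}
For $I\subseteq[d]$, an \emph{$I$--block} is a set of positions obtained by fixing the coordinates outside $I$. Let $H_I$ be the group of permutations preserving every $I$--block, and $P_I$ the uniform measure on $H_I$. We call $P_i=P_{\{i\}}$ \emph{layer $i$}. The butterfly is $B=P_d\cdots P_1$.
\end{Definition}

Let $\mu$ be an irreducible representation of a group $H$. We write $f_\mu$ for its dimension and $p_\mu\in\C[H]$ for its central idempotent. For $A\in\C[H]$, the operator norm and Schatten $p$--norm of $A$ in $\mu$ are $\|A\|_\mu$ and $\|A\|_{p,\mu}$. Put
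\[
\cN_H(A)=\sum_\mu f_\mu\|A\|_{4,\mu}^4=|H|\sum_{h\in H}|(A^*A)(h)|^2 .
\]
This quantity is unchanged by taking adjoints and is multiplicative over direct products. It can only increase if $A$ is replaced by a function $A'\ge|A|$. In the same way, the Schatten $4$--norm of a matrix can only increase under entrywise domination.

The \emph{level} of a partition $\la$ of $n$ is $m=n-\la_1$, and $\la^*$ denotes $\la$ without its first row. By Young's rule, $P_1$ vanishes in $\la$ if $\la$ has more than $n/2$ rows. We divide the remaining nontrivial partitions into two kinds.

\begin{Definition}
A partition of level $m$ is \emph{sparse} if $1\le m\le n2^{-d^{0.9}}$. It is \emph{dense} if $m>n2^{-d^{0.9}}$ and it has at most $n/2$ rows.
\end{Definition}

\begin{Lemma}\label{lem:dim}
If $\la$ is sparse, then $(n/2m)^m\le f_\la\le\binom nm f_{\la^*}$. If $\la$ is dense, then $f_\la\ge2^{m/12-1}$.
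\end{Lemma}
\begin{proof}
The upper bound is immediate from counting standard tableaux. Placing $1,\dots,m$ in the first row gives $f_\la\ge\binom{n-m}{m}\ge(n/2m)^m$.

For any $\la$, fix a standard order on the boxes of $\la^*$, and let $u=\min(\la_1,m)$. Interleaving the first $u$ of these boxes with the first $u$ boxes of the top row, in any ballot order, begins a standard tableau. So $f_\la\ge2^{u-1}$. Applying this to $\la$ or its transpose proves the last claim if the first row or column has length at least $n/12$. Otherwise every hook is shorter than $n/6$, and $f_\la\ge(6/e)^n$.
\end{proof}

All asymptotic statements are as $d\to\infty$, uniformly in $\la$.

\subsection{Routing cards}

Let $\cA$ be a set of cards, and let $x$ and $z$ be lists of positions indexed by $\cA$. There is only one path from $x_r$ to $z_r$ through a butterfly: after layer $i$, the card $r$ has the first $i$ coordinates of $z_r$ and the other coordinates of $x_r$. Two paths \emph{meet} at layer $i$ if, just before that layer, they agree outside coordinate $i$.

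Call $x$ and $z$ \emph{compatible} if no two paths are ever in the same position at the same time. In that case each pair meets at most once, and cards that meet share a coin. If there are $M$ meetings, then the probability of going from $x$ to $z$ is
\[
B(x\to z)=n^{-|\cA|}2^M .
\]
We will also use $B^{(k)}=P_{\{k+1,\dots,d\}}P_k\cdots P_1$, in which the last $d-k$ layers are replaced by a complete shuffle of each block. Thus $B^{(d)}=B$.

\begin{Definition}\label{def:routing}
Let $x$ and $y$ be lists of distinct positions. A \emph{routing} of $(x,y)$ of depth $k$ is a choice of the first $k$ coordinates of $z$ such that the paths from $x$ are disjoint through layer $k$, and so are the paths from $y$.

At each layer, the meetings of these two systems of paths are two partial matchings of $\cA$. Their union consists of paths and even cycles, where a pair matched twice counts as a cycle. Let $M$ and $M'$ be the numbers of meetings in the two systems, and $C$ the number of cycles, each summed over layers $1$ to $k$.
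\end{Definition}

\begin{Lemma}\label{lem:routing}
For any $x$ and $y$, the sum over routings of $2^{-(k|\cA|-M-M'+C)}$ is $1$.
\end{Lemma}
\begin{proof}
Choose the coordinates of $z$ one at a time. The first $i-1$ determine the matchings at layer $i$, and the only condition on the $i$th is that matched cards receive opposite bits. This leaves two choices for each component of the union. The number of components, summed over layers, is $k|\cA|-M-M'+C$. So the summand is the probability of the routing when all choices are made uniformly.
\end{proof}

When $\cA$ is the whole deck, $M=M'=kn/2$, and the lemma says that $\sum2^{-C}=1$.

\section{Mixing times}
\label{sec:mixing}

Our upper bounds all come from the following estimate.

\begin{Proposition}\label{prop:key}
For each $\delta>0$, if $d$ is large enough, then every partition $\la$ of $n$ satisfies
\[
f_\la\|B\|_{4,\la}^4\le f_\la^\delta .
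\]
In particular, $\|B\|_\la\le f_\la^{-(1-\delta)/4}$.
\end{Proposition}

\begin{Example}
When $n=4$, the butterfly vanishes in every nontrivial representation except $(2,2)$. There $P_1$ and $P_2$ project onto lines at an angle of $60^\circ$, so $B$ has the single nonzero singular value $\frac12$, and $f_\la\|B\|_{4,\la}^4=\frac18$.
\end{Example}

\begin{Corollary}\label{cor:upper}
The bounds (1) and (2) of Theorem \ref{thm:main} hold.
\end{Corollary}
\begin{proof}
Fix $p>4$. Proposition \ref{prop:key} gives
\[
f_\la\|B\|_{p,\la}^p\le f_\la^{\delta-(p-4)(1-\delta)/4}.
\]
Liebeck and Shalev \cite{LS} show that $\sum_\la f_\la^{-s}=2+O(n^{-s})$ for each fixed $s>0$. The two main terms come from the trivial and sign representations, and $B$ vanishes in the latter. Hence
\[
\sum_{\la\ne(n)}f_\la\|B\|_{p,\la}^p\le n^{-(p-4)/4+o(1)} .
\]
Fixed permutations act by unitary matrices. If $\nu$ is the law after three butterflies, then Plancherel's formula and H\"older's inequality give
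\[
\|n!\nu-1\|_2^2=\sum_{\la\ne(n)}f_\la\|\nu\|_{2,\la}^2\le\sum_{\la\ne(n)}f_\la\|B\|_{6,\la}^6 .
\]
If $\nu$ is the law after five, then Fourier inversion gives
\[
\|n!\nu-1\|_\infty\le\sum_{\la\ne(n)}f_\la\|\nu\|_{1,\la}\le\sum_{\la\ne(n)}f_\la\|B\|_{5,\la}^5 . \qedhere
\]
\end{proof}

By \cite{AD}, it follows that there is a strong stationary time which is at most five butterflies with probability $1-o(1)$. Corollary \ref{cor:upper} also gives the upper bounds in Theorem \ref{thm:zigzag}. The lower bounds come from the directions which the zigzag shuffle visits least often.

\begin{Proposition}\label{prop:lower1}
For Random Walk \ref{wal:zigzag}, the $L^2$ distance at step $3d-3$ and the uniform distance at step $5d-5$ tend to infinity.
\end{Proposition}
\begin{proof}
Put $u=n/2$, and colour red the cards which start in the half $x_d=0$. Direction $d$ is used at steps $d$, $3d-2$ and $5d-4$. At step $3d-3$, the number of red cards in that half is binomial with parameters $u$ and $\frac12$, while under the uniform distribution it is hypergeometric. So one plus the squared $L^2$ distance is at least
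\[
\sum_{j=0}^u\frac{\binom uj^24^{-u}}{\binom uj^2\big/\binom{2u}u}=(u+1)\binom{2u}u4^{-u},
\]
which tends to infinity.

Now let $v$ be the point mass at the initial set of red positions. The probability that the red cards occupy this set again at step $5d-5$ is
\[
\|P_1\cdots P_dv\|^2\ge\|P_{[d-1]}P_dv\|^2=\sum_{j=0}^u\frac{\binom uj^24^{-u}}{\binom uj^2}=(u+1)4^{-u},
\]
where norms are for counting measure on sets of $u$ positions. The uniform probability is $1/\binom{2u}u$, so the ratio is again at least the quantity above.
\end{proof}

\begin{Proposition}\label{prop:lower2}
For fixed $s$, the total variation distance of Random Walk \ref{wal:zigzag} at step $3d-2-s$ is at least $1-\frac{40}s-o(1)$.
\end{Proposition}
\begin{proof}
For each card, let $a$ and $b$ in $\{0,1\}^s$ be the last $s$ coordinates of its initial and current positions. For nonzero $\xi,\zeta\in\{0,1\}^s$, put
\[
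Z_{\xi\zeta}=n^{-1/2}\sum_{\text{cards}}(-1)^{\xi\cdot a+\zeta\cdot b}.
\]
Under the uniform distribution these converge jointly to independent standard normal variables, by the combinatorial central limit theorem \cite{Hoeffding}.

In the shuffle, the last $s$ directions have been used only around step $d$, where an independent Bene\v{s} network acted on each of $n/2^s$ subcubes of dimension $s$. So $\sqrt n\,Z_{\xi\zeta}$ is a sum of $n/2^s$ independent copies of $\sum_z(-1)^{\xi\cdot x(z)+\zeta\cdot y(z)}$, jointly in $\xi$ and $\zeta$. Here $x(z)$ and $y(z)$ are found by running two independent $s$--dimensional butterflies backwards from $z$. These copies have mean zero.

Suppose that $z$ and $z'$ first differ in coordinate $k$. Their backward paths can meet only at layer $k$, and do so with probability $2^{k-s}$. In that event their $k$th coordinates are opposite rather than independent. Therefore
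\[
\E(-1)^{\xi\cdot x(z)+\xi'\cdot x(z')}=-2^{k-s}
\]
if $\xi=\xi'$ and the first nonzero coordinate of $\xi$ is the $k$th, and the expectation is zero otherwise. When $z=z'$, it is $1$ if $\xi=\xi'$ and zero otherwise.

Let $\mathcal I_k$ be the set of $4^{s-k}$ pairs $(\xi,\zeta)$ which both have their first nonzero coordinate at $k$. Summing over $z$ and $z'$ shows that the $Z_{\xi\zeta}$ are uncorrelated, with variance $1+2^{k-s}$ on $\mathcal I_k$. By the central limit theorem they converge to independent normal variables. Now consider
\[
T=\sum_{k=1}^s2^{k-s}\sum_{(\xi,\zeta)\in\mathcal I_k}(Z_{\xi\zeta}^2-1).
\]
Its limit has mean $0$ and variance $2s$ under the uniform distribution. Under the shuffle, its limit has mean $s$ and variance at most $8s$. Apply Chebyshev's inequality to the event $T>s/2$.
\end{proof}

These propositions complete the proof of Theorem \ref{thm:zigzag}. Two butterflies of the zigzag shuffle take $2d-1$ steps and four take $4d-3$, so they also show that the numbers in Theorem \ref{thm:main} are optimal. It remains to prove Proposition \ref{prop:key}.

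\section{The key result}
\label{sec:key}

The Schatten $4$--norm of $B$ counts pairs of routings of the same $(x,y)$, so we begin by bounding the number of cycles in a routing. For sparse $\la$ we combine this bound with a cancellation. For dense $\la$, the bound is precise enough only when some layers are replaced by a complete shuffle of blocks, and most of the work is in making this replacement.

\subsection{Counting cycles}

\begin{Lemma}\label{lem:cycles}
Fix $x$ and $z$ with $B^{(k)}(x\to z)>0$. Choose $y$ with probability $B^{(k)}(y\to z)$, and let $C$ be as in Definition \ref{def:routing}.
\begin{enumerate}
\item If $k=d$, then $\E2^C\le2^{3|\cA|\sqrt d}$.
\item If $\cA$ is the whole deck and $k=d-w$ with $w\ge4\log_2(d+1)$, then $\E2^C\le\exp\left(3nd\,e^{-w^2/32d}\right)$.
\end{enumerate}
\end{Lemma}

The base $2$ is the largest for which such a bound could hold. For the whole deck and $k=d$, the event $y=x$ has probability $2^{-nd/2}$ and gives $C=nd/2$.

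\begin{proof}
We generate $y$ by running the network backwards from $z$. For a word $v$ of length $i\le k$, let $\cA_v$ be the set of cards $r$ for which $z_r$ begins with $v$. Let $X_v(r)$ and $Y_v(r)$ be the last $d-i$ coordinates of $x_r$ and $y_r$. These are injective maps on $\cA_v$.

For $i<k$, the parts of the network below $v0$ and $v1$ are independent. If $r\in\cA_{vb}$ and $Y_{vb}(r)=u$, then $Y_v(r)=(b+\omega_u,u)$, where the $\omega_u$ are fresh fair bits. Let $c_v$ be the number of cycles in $\cA_v$ at layer $i+1$. Put $C_v=c_v+C_{v0}+C_{v1}$, with $C_v=0$ for words of length $k$.

Write $\cyc$ for the number of cycles of a partial map from a set to itself. For real $q\ge1$, define
\[
F_v(q)=\max_\psi\E\left[2^{C_v}q^{\cyc(Y_v^{-1}\psi)}\right],
\]
where $\psi$ ranges over all partial maps from $\cA_v$ to $\{0,1\}^{d-i}$, injective or not. We want to bound $F_\emptyset(1)$, and we claim that
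\begin{equation}\label{eq:rec}
F_v(q)\le F_{v0}\left(\tfrac{q+1}2\right)F_{v1}(2q).
\end{equation}

Fix $\psi$, and condition on $\omega$ and on the network below $v0$. The cycles of $Y_v^{-1}\psi$ which meet $\cA_{v1}$ correspond to the cycles of its first return map to $\cA_{v1}$. This map has the form $Y_{v1}^{-1}\psi'$, where $\psi'$ is now fixed. Also $c_v=\cyc(Y_{v1}^{-1}\psi'')$, with the fixed map $\psi''=Y_{v0}X_{v0}^{-1}X_{v1}$. By convexity,
\[
2^\alpha q^\beta\le\theta(2q)^\alpha+(1-\theta)(2q)^\beta,\qquad\theta=\frac{\log2}{\log2q}.
\]
So the conditional expectation of the factors coming from $C_{v1}$, from $c_v$ and from these cycles is at most $F_{v1}(2q)$.

The remaining cycles lie inside $\cA_{v0}$. Let $\bar\psi$ be the restriction of $\psi$ to $\cA_{v0}$, with the first bit of each value deleted. Each remaining cycle is a cycle of $Y_{v0}^{-1}\bar\psi$. Conversely, a cycle of $Y_{v0}^{-1}\bar\psi$ of length $t$ is a cycle of $Y_v^{-1}\psi$ exactly when $t$ of the bits $\omega_u$ take prescribed values, and different cycles involve different bits. Averaging over $\omega$ therefore contributes at most $\frac{q+1}2$ for each cycle of $Y_{v0}^{-1}\bar\psi$. This proves \eqref{eq:rec}.

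The same inequality holds with $0$ and $1$ exchanged. Averaging the logarithms of the two versions and iterating gives
\[
\log F_\emptyset(1)\le\sum_{|v|=k}\E\log F_v(q_k),
\]
where $q_0=1$ and $q_{i+1}$ is equally likely to be $2q_i$ or $(q_i+1)/2$. Each step multiplies by $2^{\pm1}$ and adds at most $1$. So $q_k\le(d+1)2^W$, where $W$ is distributed as the maximum of a $k$--step simple random walk, and $\Pr(W\ge u)\le e^{-u^2/2d}$. Also $q_k\le2^d$.

If $k=d$, then $F_v(q)\le q^{|\cA_v|}$ at the last level, and $\E\log_2q_d\le\log_2(d+1)+\sqrt{\pi d/2}\le3\sqrt d$. This proves (1).

In case (2), $Y_v$ at the last level is a uniform bijection between sets of size $N=2^w$. Expand $q^{\cyc}$ as a sum over sets of cycles, with weight $q-1$ for each cycle. A prescribed permutation of a prescribed set of $t$ cards occurs with probability at most $(N-t)!/N!$, so
\[
F_v(q)\le\sum_{t=0}^N\frac{(q-1)q\cdots(q+t-2)}{t!}=\prod_{i=1}^N\left(1+\frac{q-1}i\right)\le\min\left(e^{q(1+w)},q^N\right).
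\]
We have $\Pr(q_k>\sqrt N)\le\Pr(W\ge w/4)\le e^{-w^2/32d}$. Summing over the $n/N$ words $v$ gives
\[
\log F_\emptyset(1)\le n(1+w)2^{-w/2}+nd\,e^{-w^2/32d}\le3nd\,e^{-w^2/32d}. \qedhere
\]
\end{proof}

\begin{Corollary}\label{cor:block}
If $k=d-w$ and $w\ge4\log_2(d+1)$, then
\[
\cN_{S_n}(B^{(k)})\le\exp\left(3nd\,e^{-w^2/32d}\right).
\]
The same bound holds for $P_d\cdots P_{w+1}P_{[w]}$.
\end{Corollary}
\begin{proof}
Let $A=B^{(k)}$, fix a list $x$ of all positions, and put $u=2^{-nk}/((2^w)!)^{2^k}$. If $g$ takes $x$ to $y$, then $(A^*A)(g)$ is $u$ times the number of routings of $(x,y)$. By Lemma \ref{lem:routing} and the Cauchy--Schwarz inequality, the square of this number is at most the sum of $2^C$ over routings. Hence
\[
\sum_g(A^*A)(g)^2\le u\sum_zA(x\to z)\sum_yA(y\to z)2^C .
\]
Apply Lemma \ref{lem:cycles} to the inner sum, and note that $n!\,u\le1$ by the multinomial theorem. For the last claim, take the adjoint and reverse the order of the coordinates.
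\end{proof}

\subsection{Sparse partitions}

\begin{Proposition}\label{prop:sparse}
If $\la$ is sparse, then $f_\la\|B\|_{4,\la}^4\le f_\la^{o(1)}$.
\end{Proposition}
\begin{proof}
Let $\la$ have level $m$, and put $j=\log_2(n/m)\ge d^{0.9}$. We follow $m$ cards. For a set $S$ of these cards, let $\Phi_S(x,z)=n^{|S|}B(x_S\to z_S)$. Define a matrix, indexed by lists of $m$ distinct positions, by
\[
K(x,z)=n^{-m}\sum_{S\subseteq[m]}(-1)^{m-|S|}\Phi_S(x,z).
\]
By Young's rule, $\la$ occurs $f_{\la^*}$ times among functions of $z$, and these copies are orthogonal to every function of fewer than $m$ entries of $z$. So only the term $S=[m]$ acts on them, and
\[
f_{\la^*}\|B\|_{4,\la}^4\le\|K\|_4^4 .
\]
By Lemma \ref{lem:dim}, it is enough to show that $\|K\|_4^4\le(m/n)^m2^{o(mj)}$.

If some card meets no other card, then adding it to $S$ does not change $\Phi_S$, and $K(x,z)=0$. So $|K|$ is at most $n^{-m}\sum_S\Phi_S$ times the indicator that every card meets another.

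\emph{Heavy and light cards.} Put $h=\lceil d^{0.8}\rceil$ and $s=\lceil d^{0.3}\rceil$. Divide the layers into $L=\lceil d/h\rceil$ intervals of length at most $h$. During an interval $I$, each path stays in one $I$--block. Call this block \emph{crowded} if it holds at least $s$ of the $m$ paths. Let $E$ record the crowded blocks of every interval. Call a card \emph{heavy} if it visits $E$, meaning that it is in a crowded block during the corresponding interval. Let $\Lambda$ be the set of heavy cards, and call the others \emph{light}.

Each interval has at most $m/s$ crowded blocks, so the number of possible triples $(S,\Lambda,E)$ is at most
\[
4^m(ens/m)^{Lm/s}=2^{o(mj)} .
\]
By the triangle inequality we may fix one triple. For large $d$, the proportions of positions covered by $E$, summed over intervals, total at most $p=2^hm/n<1$.

When $\Phi_S\ne0$, a card of $S$ has at most $s$ meetings with cards of $S$ during any interval in which its block is not crowded. Put $\cA=S\cap\Lambda$. Then $\Phi_S\le2^{msL}\Phi_\cA$, and the paths of $\cA$ have the following property, which we call $\mathcal R$: each visits $E$, and has at most $sL$ meetings with the others before it first does so.

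\emph{The light cards.} Suppose there are $l$ of them. Fix the paths of the heavy cards, and consider the matrix, indexed by the positions of the light cards, which is $n^{-l}$ if every light card meets some card and zero otherwise. Its squared Hilbert--Schmidt norm is the probability of this event for independent uniform paths.

Two-colouring a spanning forest of the meeting graph gives a set of at least $l/2$ light cards, each of which meets a card outside the set. A uniform path meets one of $m$ given paths with probability at most $2md/n$. So the probability is at most $2^l(2md/n)^{l/2}$, and the fourth power of the Schatten $4$--norm is at most $(8md/n)^l$. By H\"older's inequality, the Schatten $4$--norm of a block matrix is at most that of the matrix of Schatten $4$--norms of its blocks. We may therefore take out this factor and discard the light cards.

\emph{Heavy cards outside $S$.} Each of these contributes a tensor factor with entries $n^{-1}$ on paths visiting $E$. The fourth power of its norm is at most $p^2\le p$.

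\emph{The cards of $\cA$.} We are left with the matrix $K_\cA(x,z)=B(x\to z)\mathbf 1_{\mathcal R}(x,z)$. For a routing $z$ of $(x,y)$,
\[
B(x\to z)B(y\to z)=n^{-|\cA|}2^C\cdot2^{-(d|\cA|-M-M'+C)} .
\]
By Lemma \ref{lem:routing} and the Cauchy--Schwarz inequality,
\[
(K_\cA K_\cA^*)(x,y)^2\le n^{-|\cA|}\sum_zB(x\to z)\mathbf 1_{\mathcal R}(x,z)B(y\to z)2^C .
\]
Summing over $y$ with Lemma \ref{lem:cycles}, and then over $x$, gives
\[
\|K_\cA\|_4^4\le2^{3|\cA|\sqrt d}\,n^{-|\cA|}\sum_{x,z}B(x\to z)\mathbf 1_{\mathcal R}(x,z).
\]
To bound the last sum, stop each path at the start of the first interval in which it visits $E$. The stopped paths share at most $|\cA|sL$ coins. So the probability of following them is at most $2^{|\cA|sL}$ times what it would be for independent cards. An independent card with a uniform starting position visits $E$ with probability at most $p$. Thus $\|K_\cA\|_4^4\le(2^{3\sqrt d+sL}p)^{|\cA|}$.

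Every card has now contributed at most $2^{O(d^{0.8})}m/n$, and $d^{0.8}=o(j)$.
\end{proof}

\subsection{Dense partitions}

From now on $w=\lceil d^{0.96}\rceil$. If $\la$ is dense and $D=\log f_\la$, then Lemma \ref{lem:dim} gives
\begin{equation}\label{eq:small}
n^{0.9}+nd\,2^{-w/2}+nd\,e^{-w^2/32d}=o(D).
\end{equation}
Let $G_k=H_{\{k+1,\dots,d\}}$ be the group which preserves the first $k$ coordinates. We will find a block of layers near the start of the butterfly to which Corollary \ref{cor:block} can be applied, at the cost of inserting projections among the earlier layers. The next result deals with those earlier layers.

\begin{Proposition}\label{prop:cross}
Fix an integer $J$. Let $\la$ be dense and $\ell\le Jw$. Let $S=P_\ell U_\ell\cdots P_1U_1$, where $U_k\in\C[G_{k-1}]$ has norm at most $1$ in every representation. Then for every $R\in\C[G_\ell]$,
\[
f_\la\|RS\|_{4,\la}^4\le f_\la^{o(1)}\cN_{G_\ell}(R).
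\]
\end{Proposition}

The proof realises $\la$ inside a tensor space. Put $\kappa=\lfloor n^{1/4}\rfloor$ and $V=V_0\oplus V_1$, where each summand is $\C^\kappa$. As in \cite{BR}, let $S_u$ permute the factors of $V^{\otimes u}$, with a sign whenever two factors from $V_1$ are exchanged. This commutes with the action of $U(V_0)\times U(V_1)$, and Schur--Weyl duality gives
\[
V^{\otimes u}=\bigoplus_\gamma W_\gamma\otimes E_\gamma,\qquad E_\gamma=\Ind\left(S^{\gamma^0}\otimes S^{(\gamma^1)'}\right).
\]
Here a \emph{type} $\gamma=(\gamma^0,\gamma^1)$ is a pair of partitions of total size $u$, each with at most $\kappa$ rows. The prime denotes the transpose, and $W_\gamma$ is irreducible for the unitary groups. For $u\le n$, the number of types and the dimensions of the $W_\gamma$ are $n^{O(\kappa^2)}$.

Write $\gamma_1,\dots,\gamma_{2\kappa}$ for all the row lengths, and put $\Ent(\gamma)=\sum\gamma_i\log(u/\gamma_i)$. Let $\Omega$ be the operator which is $e^{-\Ent(\gamma)/2}$ on the summand of type $\gamma$. A \emph{state} is a positive semidefinite matrix $\rho=\rho_0\oplus\rho_1$ on $V$ with trace $1$. The following estimates are of a kind familiar from \cite{KW}.

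\begin{Lemma}\label{lem:types}
For $u\le n$, the following hold.
\begin{enumerate}
\item $\dim E_\gamma\le e^{\Ent(\gamma)}$, and every irreducible constituent of $E_\gamma$ has dimension at least $n^{-O(\kappa^2)}e^{\Ent(\gamma)}$.
\item $(\sqrt\rho)^{\otimes u}\le\Omega$ for every state $\rho$.
\item $\Omega\le n^{O(\kappa^2)}\int(\sqrt\rho)^{\otimes u}\,d\nu(\rho)$, for a probability measure $\nu$ on states which does not depend on $u$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The multinomial coefficient $u!/\prod\gamma_i!$ lies between $(n+1)^{-2\kappa}e^{\Ent(\gamma)}$ and $e^{\Ent(\gamma)}$, and is at least $\dim E_\gamma$. By the Littlewood--Richardson rule, a constituent $\tau$ contains $\gamma^0$ and $(\gamma^1)'$, and has $\tau_{\kappa+1}\le\kappa$. Treating the $\kappa\times\kappa$ corner separately, the product of its hook lengths is at most $n^{\kappa^2}\prod_{i\le\kappa}\tau_i!\,\tau_i'!$. The $2\kappa$ numbers $\tau_i$ and $\tau_i'$ exceed the corresponding $\gamma_i$ by at most $\kappa^2$ in total. So the product is at most $n^{2\kappa^2}\prod\gamma_i!$, which proves (1).

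Let $t_i$ be the eigenvalues of $\rho$, in decreasing order within each of $\rho_0$ and $\rho_1$. The largest eigenvalue of $(\sqrt\rho)^{\otimes u}$ on type $\gamma$ is attained at the highest weight, and is $\prod t_i^{\gamma_i/2}\le e^{-\Ent(\gamma)/2}$. This proves (2).

Equality holds when $t_i=\gamma_i/u$. Average $(\sqrt\rho)^{\otimes u}$ over unitary conjugates of this state. By Schur's lemma, the result on type $\gamma$ is a scalar, which is at least $e^{-\Ent(\gamma)/2}/\dim W_\gamma$. Mixing over all types of size at most $n$ proves (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cross}]
Let $\alpha$ be the part of $\la$ in its first $\kappa$ rows or first $\kappa$ columns. The remaining boxes form a partition $\beta$, of size $b$ say, and $S^\la$ occurs in $\Ind(S^\alpha\otimes S^\beta)$. In particular $f_\la\le\binom nbf_\alpha f_\beta$.

We first check that
\begin{equation}\label{eq:deep}
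2^{b\ell}\binom nb=e^{o(D)} .
\end{equation}
If $b\le n2^{-2d^{0.9}}$, then $bd=o(D)$, which is enough. Otherwise $\ell+\log(en/b)=o(d)$. The hooks of $\beta$ have length at most $2n/\kappa$, so $f_\la\ge f_\beta\ge(b\kappa/2en)^b\ge n^{b/10}$. Hence $bd=O(D)$, and \eqref{eq:deep} again follows.

Consider the $S_n$--module
\[
\cW=\Ind_{S_{n-b}\times S_b}^{S_n}\left(V^{\otimes(n-b)}\otimes S^\beta\right).
\]
It is a direct sum over sets $T$ of $b$ \emph{marked} positions, with one factor $V$ for each unmarked position. For $k\le\ell$, the orbits of $G_k$ are $2^k$ blocks of positions, indexed by words $v$ of length $k$. Decomposing the unmarked factors in each block by type splits $\cW$ according to lists $\gamma=(\gamma_v)$, and $G_k$ preserves each piece. Put $\Ent(\gamma)=\sum_v\Ent(\gamma_v)$, and let $\Omega_k$ be $e^{-\Ent(\gamma)/2}$ on the piece $\gamma$. Thus $\Omega_k$ commutes with $G_k$.

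Below, $\eps$ denotes quantities of size $O(2^\ell\kappa^2\log n)$. Since $\ell=o(d)$, we have $(\ell+1)\eps=o(D)$ by \eqref{eq:small}.

\emph{Passing through one layer.} We claim that
\begin{equation}\label{eq:layer}
P_k\Omega_kP_k\le e^\eps\,\Omega_{k-1}.
\end{equation}
Given a state $\rho_v$ for each block, let $\Gamma(\rho)$ act by $\sqrt{\rho_v}$ at every unmarked position of block $v$. By Lemma \ref{lem:types}(3), $\Omega_k$ is at most $e^\eps$ times an average of such operators.

The product $P_k\Gamma(\rho)P_k$ is unchanged if $\Gamma(\rho)$ is first averaged under conjugation by $H_{\{k\}}$. On each summand $T$, this average is a tensor product over the edges in direction $k$. Consider an edge between blocks with states $\sigma$ and $\sigma'$, and put $\bar\sigma=(\sigma+\sigma')/2$. According to whether the edge has no marked end or one, its factor satisfies
\[
\tfrac12\left(\sqrt\sigma\otimes\sqrt{\sigma'}+\sqrt{\sigma'}\otimes\sqrt\sigma\right)\le\sqrt{\bar\sigma}\otimes\sqrt{\bar\sigma}
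\quad\text{or}\quad
\tfrac12\left(\sqrt\sigma+\sqrt{\sigma'}\right)\le\sqrt{\bar\sigma}.
\]
The first inequality is the theorem of Lieb and Ando \cite{Lieb,Ando} that $(X,Y)\mapsto X^{1/2}\otimes Y^{1/2}$ is jointly operator concave on positive semidefinite matrices. The second is operator concavity of the square root. An edge with two marked ends contributes the identity.

So the average is at most $\Gamma(\bar\rho)$, where $\bar\rho$ has one state for each block of $G_{k-1}$. By Lemma \ref{lem:types}(2), $\Gamma(\bar\rho)\le\Omega_{k-1}$. Since $P_k$ is a projection commuting with $\Omega_{k-1}$, this proves \eqref{eq:layer}.

Each $U_k$ is a contraction commuting with $\Omega_{k-1}$, so iterating gives $S^*\Omega_\ell S\le e^{\ell\eps}\Omega_0$. Now $S^\alpha$ occurs in some $E_\gamma$: take $\gamma^0$ to be the first $\kappa$ rows of $\alpha$, and $(\gamma^1)'$ the rest. By Lemma \ref{lem:types}(1), $\cW$ therefore contains a copy of $S^\la$ on which $\Omega_0\le f_\alpha^{-1/2}$. We work with this copy.

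\emph{Restricting to $G_\ell$.} Let $\mu$ be an irreducible representation of $G_\ell$ which occurs in the piece $\gamma$. By Frobenius reciprocity, the restriction of $\mu$ to the stabiliser of some $T$ contains the tensor product of one constituent of each $E_{\gamma_v}$ with a constituent of the restriction of $S^\beta$ to a Young subgroup. That subgroup has index at most $2^{b\ell}$ in $S_b$, so the last constituent has dimension at least $2^{-b\ell}f_\beta$. By Lemma \ref{lem:types}(1),
\[
e^{\Ent(\gamma)}\le Q_\mu:=e^\eps2^{b\ell}f_\mu/f_\beta .
\]
This has two consequences. First, $p_\mu\le Q_\mu^{1/2}\Omega_\ell$, and so by \eqref{eq:deep},
\[
\|p_\mu S\|_\la^4\le e^{2\ell\eps}Q_\mu/f_\alpha\le e^{o(D)}f_\mu/f_\la .
\]
Second, the pieces in which $\mu$ occurs have total dimension at most $e^\eps\binom nbf_\beta Q_\mu=e^{o(D)}f_\mu$. So $\mu$ has multiplicity at most $e^{o(D)}$ in $S^\la$. Together these give
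\[
f_\la\|Rp_\mu S\|_{4,\la}^4\le f_\la\|Rp_\mu\|_{4,\la}^4\|p_\mu S\|_\la^4\le e^{o(D)}f_\mu\|R\|_{4,\mu}^4\le e^{o(D)}\cN_{G_\ell}(R).
\]
An integer $N$ has at most $e^{3\sqrt N}$ partitions, so $G_\ell$ has at most $\exp(3\cdot2^\ell\sqrt n)=e^{o(D)}$ irreducible representations. Summing over $\mu$ with the triangle inequality completes the proof.
\end{proof}

We can now bound the butterfly in terms of shorter butterflies.

\begin{Proposition}\label{prop:dense}
Fix $\eta>0$ and an integer $J$, and let $d$ be large in terms of these alone. Suppose that $a>0$, and that the butterfly of dimension $w$ has norm at most $f_\mu^{-a}$ in every irreducible representation $\mu$. Then for each dense $\la$ we can write $B=B'+B''$, with
\[
f_\la\|B'\|_{4,\la}^4\le f_\la^{9\eta}\qquad\text{and}\qquad\|B''\|_\la\le f_\la^{-a\eta J}.
\]
\end{Proposition}
\begin{proof}
Let $I_1,\dots,I_J$ be the first $J$ intervals of $w$ consecutive layers. Let $Z_i$ be the product of the layers in $I_i$, and $Y_i$ the product of all later layers. Let $e_i$ be the sum of the idempotents $p_\mu$ of $H_{I_i}$ with $f_\mu\le f_\la^\eta$. Put
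\[
R_i=Y_iZ_ie_i,\qquad S_i=Z_{i-1}(1-e_{i-1})\cdots Z_1(1-e_1).
\]
Then $B=B'+B''$, where $B'=\sum_{i=1}^JR_iS_i$ and $B''=Y_JS_{J+1}$.

The element $Z_i$ is a product of independent butterflies of dimension $w$, one on each $I_i$--block. So $Z_i(1-e_i)$ has norm at most $f_\la^{-a\eta}$, which gives the bound on $B''$.

The group $H_{I_i}$ has at most $\exp(3n2^{-w/2})$ irreducible representations, and $|p_\mu(h)|\le f_\mu^2/|H_{I_i}|$ for every $h$. As $Z_i$ is a probability measure on this group, \eqref{eq:small} gives the pointwise bound
\[
|R_i|\le f_\la^{2\eta+o(1)}\,Y_iP_{I_i}.
\]
Put $\ell=(i-1)w$. Applying Corollary \ref{cor:block} in each of the $2^\ell$ blocks of $G_\ell$, and using \eqref{eq:small} again, we get $\cN_{G_\ell}(R_i)\le f_\la^{8\eta+o(1)}$. Finally, $S_i$ has the form required in Proposition \ref{prop:cross}, so $f_\la\|R_iS_i\|_{4,\la}^4\le f_\la^{8\eta+o(1)}$. Summing over $i$ gives the bound on $B'$.
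\end{proof}

We use this proposition twice, first to get some positive exponent $a$, and then to get the sharp one.

\begin{Lemma}\label{lem:crude}
There is an absolute constant $a>0$ such that $\|B\|_\la\le f_\la^{-a}$ for all $d\ge1$ and all $\la$.
\end{Lemma}
\begin{proof}
We start with a much weaker bound. Let $v$ be a unit vector in a nontrivial irreducible representation, and put $v_i=P_i\cdots P_1v$ and $\theta^2=1-\|Bv\|^2$. Then $\theta^2=\sum_i\|v_i-v_{i-1}\|^2$, so $\|v_i-v\|\le\theta\sqrt d$. A transposition along an edge in direction $i$ fixes $v_i$, and so moves $v$ by at most $2\theta\sqrt d$. Every permutation is a product of at most $2nd$ such transpositions. Averaging over $S_n$ gives $1\le4nd^{3/2}\theta$, so $\theta^2\ge n^{-9}$. Since $\log f_\la\le n^2/2$, we get
\[
\|B\|_\la\le f_\la^{-n^{-11}} .
\]

Take $\eta=\frac1{18}$ and $J=36$. Choose $d_0$ so that for $d>d_0$, we have $w<d$, Proposition \ref{prop:dense} applies, sparse partitions have $\|B\|_\la\le f_\la^{-1/8}$, and dense partitions have $f_\la^{1/16}\ge2n^{11}$. Put $a=2^{-11d_0}$. The lemma then holds for $d\le d_0$, and we continue by induction on $d$.

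Only dense $\la$ need an argument. With $t=f_\la^{-a}$, Proposition \ref{prop:dense} gives $\|B\|_\la\le f_\la^{-1/8}+t^2$. Now $t\ge f_\la^{-1/16}$, and $1-t\ge a/2\ge\frac12n^{-11}\ge f_\la^{-1/16}$. So $f_\la^{-1/8}\le t(1-t)$, and $\|B\|_\la\le t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
The claim is immediate if $\la=(n)$ or if $\la$ has more than $n/2$ rows, and Proposition \ref{prop:sparse} covers sparse $\la$. For dense $\la$, apply Proposition \ref{prop:dense} with $a$ from Lemma \ref{lem:crude}, $\eta=\delta/10$ and $J=\lceil1/(a\eta)\rceil$. Then $\|B''\|_\la\le f_\la^{-1}$, so $f_\la\|B''\|_{4,\la}^4\le1$. For large $d$, it follows that
\[
f_\la\|B\|_{4,\la}^4\le16f_\la^{9\eta}\le f_\la^\delta . \qedhere
\]
\end{proof}

\section{Further work}

We have not determined the separation mixing time of the zigzag shuffle. Theorem \ref{thm:zigzag} places it between $3d-O(1)$ and $5d-4$. The lower bound for uniform distance comes from orders which are too likely, and separation distance does not see these. The strong stationary time supplied by Theorem \ref{thm:main} is also not explicit, because its stopping rule uses the law of the shuffle. It would be interesting to find a marking scheme, in the spirit of \cite{White}, which certifies a uniform deck after a bounded number of butterflies.

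\end{document}
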